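\documentclass[a4paper,12pt,oneside]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{ }{#1 \thmnote{#3}}
\theoremstyle{named}
\newtheorem*{namedtheorem}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\mix}{\mathrm{mix}}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}
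\title{Random 3-manifolds, $L$-spaces\\ and tight contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that a random Heegaard splitting of fixed genus $g\geq 2$ is not an $L$-space, and that for $g\geq 4$ it carries a tight contact structure, with probability tending to one. The same holds for random integer homology spheres. The second result relies on a theorem on Dehn fillings: if the $0$-surgery on a null-homologous knot in a rational homology sphere is irreducible and has non-zero Thurston norm, then all the $1/n$-surgeries, with at most one exception, carry a tight contact structure for one of their two orientations.
\end{abstract}

\section{Introduction}

The $L$-space conjecture \cite{BGW, J} splits the irreducible rational homology 3-spheres into two classes. The first consists of the $L$-spaces (see Definition \ref{defn:Lspace}). All the other manifolds should support a co-orientable taut foliation and have left-orderable fundamental group. Among small hyperbolic manifolds both classes are well represented. Dunfield \cite{D} found that $47.0\%$ of the $307{,}301$ manifolds in his census are $L$-spaces. Battista, Ferrari and Santoro \cite{BFS} extended his method to larger volumes and found 6 $L$-spaces among 29 dodecahedral manifolds. They used two of them to build explicit hyperbolic 4-manifolds with vanishing Seiberg-Witten invariants, by the criterion of Agol and Lin \cite{AL}.

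A census cannot tell to which class a typical complicated manifold belongs. In this paper we settle this for the random Heegaard splittings of Dunfield and Thurston \cite{DT}.

Throughout the paper, $S$ is a closed oriented surface of genus $g\geq 2$, and $H_-$, $H_+$ are two handlebodies whose boundaries are identified with $S$ in an arbitrary but fixed way. Gluing them by $w\in\Mod(S)$ gives a closed oriented 3-manifold $M(w)$.

\begin{definition}\label{defn:admissible}
A probability measure $\nu$ on $\Mod(S)$ is \emph{admissible} if it is symmetric, it has finite support, and the subgroup generated by its support contains a non-trivial power of each separating Dehn twist. We denote by $w_n$ the product of $n$ independent elements with law $\nu$, and we call $M(w_n)$ a \emph{random 3-manifold}.
\end{definition}

For instance, the support can be a symmetric generating set of $\Mod(S)$, of a finite index subgroup, or of the Torelli group if $g\geq 3$. In the last case, starting from a splitting of $S^3$, one gets random integer homology spheres.

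\begin{theorem}\label{thm:notL}
Let $g\geq 2$ and let $\nu$ be admissible. There is $C>0$ such that for all $n\geq 2$
\[
\Prob\big(M(w_n)\text{ is an $L$-space}\big)\leq \frac{C}{\log n}.
\]
\end{theorem}

So the abundance of $L$-spaces in the censuses does not persist in this model. In view of Theorem \ref{thm:notL}, the $L$-space conjecture predicts that a random 3-manifold has a taut foliation, and hence a tight contact structure \cite{ET, Bow, KR}.

The existence of tight contact structures is itself a basic open problem. They exist on irreducible manifolds with $b_1>0$ \cite{G, ET} and on irreducible toroidal manifolds \cite{HKM}, and the Seifert fibered case is understood \cite{LS}. It is not known whether every closed hyperbolic 3-manifold carries one, even if the orientation can be chosen freely. With probability tending to one, a random 3-manifold is hyperbolic \cite{Mah}, and it is a rational homology sphere when $\nu$ generates $\Mod(S)$ \cite{DT}. It therefore escapes all these results.

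\begin{question}\label{qst1}
Does a random 3-manifold carry a tight contact structure?
\end{question}

We say that an oriented manifold $M$ is \emph{tight} if $M$ or $-M$ carries a positive tight contact structure. We prove the following:

\begin{theorem}\label{thm:tight}
Let $g\geq 4$ and let $\nu$ be admissible. There is $C>0$ such that for all $n\geq 2$
\[
\Prob\big(M(w_n)\text{ is tight}\big)\geq 1-\frac{C}{\log n}.
\]
\end{theorem}

The main ingredient is a statement with no probability in it. Let $Y$ be the exterior of a null-homologous knot, with meridian $\mu$ and Seifert longitude $\lambda$. For $t=p/q\in\Q$ we denote by $Y(t)$ the filling along $q\mu+p\lambda$, and we denote by $Y(\lambda)$ the filling along $\lambda$. Thus $Y(n)$ is the $1/n$-surgery and $Y(\lambda)$ is the $0$-surgery.

\begin{theorem}\label{thm:fillings}
Let $Y$ be the exterior of a null-homologous knot in a rational homology sphere. Suppose that $Y(\lambda)$ is irreducible and that its Thurston norm is not zero. Then there is $n_0\in\Z$ such that $Y(t)$ is tight for every $t\in\Q$ with $|t-n_0|\geq 1$. Tightness is detected by the Ozsv\'ath-Szab\'o contact invariant.
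\end{theorem}

The point of Theorem \ref{thm:fillings} is that the length of the excluded interval does not depend on the knot or on the ambient manifold. The construction of taut foliations by Li and Roberts \cite{LR} covers the slopes close to the longitude, but how close they must be depends on the knot, and this is not enough for random manifolds. The closest result that we know is due to Li, Wan and Zhou \cite{LWZ}: all the negative surgeries on a knot in $S^3$ carry tight contact structures. Earlier results of this kind, for fibered knots and for contact surgeries, are in \cite{HP, MT}.

To prove Theorem \ref{thm:fillings} we start with the two contact structures that approximate a taut foliation on $Y(\lambda)$. Their invariants are dual to each other, so the surgery exact triangle cannot kill both. Playing a taut foliation on the $0$-surgery against the exact triangle is an idea of Kronheimer, Mrowka, Ozsv\'ath and Szab\'o \cite{KMOS}. Here we add Baldwin's capping off theorem \cite{Bal}, which shows that the surviving class is again a contact invariant.

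To pass to random manifolds, we find a place in the random word where a power of a separating Dehn twist can be resampled. Changing the exponent is a $1/n$-surgery on a null-homologous knot, and at most two exponents can give a bad outcome. Splitting off a part of the measure in order to resample it is a standard device, see for instance \cite{Gou}.

We stress that we do not prove the $L$-space conjecture for random 3-manifolds: we construct neither taut foliations nor left-orders. Moreover, Theorem \ref{thm:tight} does not tell which of the two orientations works, and it leaves out genus 2 and 3.

\medskip

\textbf{Structure of the paper.} In Section \ref{sec:counting} we bound the number of $L$-spaces among the $1/n$-surgeries on a knot, and we study the knots that lie on a Heegaard surface. Section \ref{sec:building} is devoted to Theorem \ref{thm:fillings}: the tools are listed in Section \ref{sec:tools}, the dual pair of classes is produced in Section \ref{sec:dual}, and the proof is completed in Section \ref{sec:fillings}. Theorems \ref{thm:notL} and \ref{thm:tight} are proved in Section \ref{sec:random}. Section \ref{sec:questions} lists some open problems.

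\section{Counting $L$-spaces}\label{sec:counting}

All the Floer homology groups have coefficients in $\F=\Z/2$.

\begin{definition}\label{defn:Lspace}
An \emph{$L$-space} is a rational homology sphere $M$ such that $\dim\widehat{HF}(M)=|H_1(M,\Z)|$. A knot $K$ in an $L$-space $M$ is \emph{Floer simple} if $\dim \widehat{HFK}(M,K)=|H_1(M,\Z)|$.
\end{definition}

A manifold that is an $L$-space with integer coefficients, as in \cite{BFS}, is also one in this sense. Hence Theorem \ref{thm:notL} holds for both definitions.

\subsection{$L$-space fillings of a null-homologous knot}

We use the following two results.

\begin{theorem}[Rasmussen-Rasmussen {\cite[Theorem 1.6 and Section 3]{RR}}]\label{thm:RR}
Let $Y$ be a rational homology solid torus with at least two $L$-space filling slopes. The set of these slopes is either the complement of the homological longitude or a closed interval that does not contain it. If a slope lies in the interior of this set, the core of the corresponding filling is a Floer simple knot.
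\end{theorem}

\begin{theorem}[Ni-Wu \cite{NW}]\label{thm:NW}
A Floer simple knot in an $L$-space minimizes the rational genus in its homology class. In particular, if it is null-homologous then it bounds a disc.
\end{theorem}

Let $Y$ be the exterior of a null-homologous knot $K$ in a closed oriented 3-manifold $M$. For every $n\in\Z$ the core of the filling $Y(n)$ is isotopic to $\lambda$, so it is null-homologous, and $H_1(Y(n),\Z)\cong H_1(M,\Z)$. The next fact is surely familiar to experts.

\begin{prop}\label{prop:two}
If $Y(\lambda)$ is irreducible, then $Y(n)$ is an $L$-space for at most two integers $n$.
\end{prop}

\begin{proof}
Suppose that $Y(n_1)$, $Y(n_2)$ and $Y(n_3)$ are $L$-spaces, with $n_1<n_2<n_3$. Then $Y$ is a rational homology solid torus. The parameter $t$ identifies the slopes other than $\lambda$ with $\Q$, so by Theorem \ref{thm:RR} the slope $n_2$ lies in the interior of the set of $L$-space slopes. The core of $Y(n_2)$ is then Floer simple and null-homologous. By Theorem \ref{thm:NW} the curve $\lambda$ bounds a disc in $Y$. This disc closes up to a non-separating sphere in $Y(\lambda)$, a contradiction.
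\end{proof}

\subsection{Twisting a Heegaard splitting}

We denote by $d$ the distance in the curve graph. The \emph{disc set} of a handlebody or compression body bounded by $S$ is the set of essential curves in $S$ that bound discs in it. The \emph{distance} of a Heegaard splitting is the distance between its two disc sets. We need the following standard fact, see \cite{CG, Hem, Tho} and, for manifolds with boundary, \cite{Sch}.

\begin{theorem}\label{thm:distance}
A compact orientable 3-manifold that has a Heegaard splitting of distance at least $3$ contains no essential sphere, disc, annulus or torus.
\end{theorem}

Let now $M=H\cup_S H'$ be a Heegaard splitting with disc sets $\D$ and $\D'$, and let $c\subset S$ be an essential separating curve. Each half of $S$ is a Seifert surface for $c$. Hence $c$ is a null-homologous knot, and its surface framing is the longitude $\lambda$. Let $Y$ be its exterior and $T_c$ the Dehn twist along it. By the usual correspondence between twists and surgeries, the splitting with disc sets $\D$ and $T_c^n\D'$ describes the manifold $Y(\pm n)$, where the sign depends only on conventions.

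\begin{lemma}\label{lem:twist}
Suppose that $d(c,\D)\geq 3$ and $d(c,\D')\geq 3$. Then $Y$ and $Y(\lambda)$ are irreducible. If moreover both halves of $S$ have genus at least $2$, the Thurston norm of $Y(\lambda)$ is not zero.
\end{lemma}

\begin{proof}
The surface $S\setminus c$ is incompressible in both handlebodies, since $c$ meets all their essential discs. The manifold $Y$ is obtained by gluing the handlebodies along this surface, so it is irreducible.

Let $X$ and $X'$ be obtained from $H$ and $H'$ by attaching a 2-handle along $c$. Then $Y(\lambda)=X\cup X'$, and the common boundary $\Sigma$ consists of the two halves of $S$, capped with discs. The surface $S$ splits $X$ into $H$ and a compression body with one 2-handle. Since $c$ is separating, the disc set of this compression body is $\{c\}$. Therefore Theorem \ref{thm:distance} applies to $X$, and likewise to $X'$. In particular $X$ and $X'$ are irreducible and $\Sigma$ is incompressible in both, so $Y(\lambda)$ is irreducible.

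Suppose that both components of $\Sigma$ have genus at least $2$. They are non-separating, so $H_2(Y(\lambda),\Z)\neq 0$. If the Thurston norm vanished, $Y(\lambda)$ would contain a homologically non-trivial torus, which is incompressible because $Y(\lambda)$ is irreducible. Isotope this torus so that it meets $\Sigma$ minimally. If it is disjoint from $\Sigma$, it is an essential torus in $X$ or $X'$. Otherwise $\Sigma$ cuts it into essential annuli. Both cases contradict Theorem \ref{thm:distance}.
\end{proof}

\section{Building the contact structures}\label{sec:building}

The goal of this section is Theorem \ref{thm:fillings}.

\subsection{Tools from Heegaard Floer homology}\label{sec:tools}

We first fix the notation for cobordism maps. Everything in the following list is in \cite{OS2, OS4}.

\begin{itemize}
\item A cobordism $W$ from $Z_1$ to $Z_2$ with a spin$^c$ structure $\s$ induces maps $F^\pm_{W,\s}\colon HF^\pm(Z_1)\to HF^\pm(Z_2)$. They commute with the connecting homomorphism $\delta\colon HF^+\to HF^-$. We write $F^+_W$ for the sum over all the spin$^c$ structures. The composition of two such maps is the sum of the maps given by all the spin$^c$ structures on the union that restrict to the given ones.

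\item There is a pairing $\langle\cdot,\cdot\rangle\colon HF^+(-Z)\otimes HF^-(Z)\to\F$. If $W^t$ denotes the manifold $W$ seen as a cobordism from $-Z_2$ to $-Z_1$, then
\begin{equation}\label{eq:duality}
\langle F^+_{W^t,\s}(x),y\rangle=\langle x,F^-_{W,\s}(y)\rangle .
\end{equation}

\item If $b_2^+(W)\geq 2$ there is a mixed map $F^{\mix}_{W,\s}\colon HF^-(Z_1)\to HF^+(Z_2)$, and it follows from its definition that $\delta\circ F^{\mix}_{W,\s}=F^-_{W,\s}$. Let $\Theta$ be the top generator of $HF^-(S^3)$. If $X$ is closed and $b_2^+(X)\geq 2$, we remove two balls from $X$ and set
\[
\Phi(X,\s)=\langle F^{\mix}_{X,\s}(\Theta),\Theta\rangle\in\F .
\]
For degree reasons, this number vanishes unless $c_1(\s)^2=2\chi(X)+3\sigma(X)$.

\item If $Z_r$ denotes the $r$-surgery on a framed knot in $Z$, for each $r\in\Z$ the sequence
\begin{equation}\label{eq:triangle}
HF^+(Z_{r+1})\longrightarrow HF^+(Z)\longrightarrow HF^+(Z_r)
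\end{equation}
is exact, the maps being induced by the 2-handle cobordisms.
\end{itemize}

A positive contact structure $\xi$ on $Z$ has an invariant $c^+(\xi)\in HF^+(-Z)$, which lies in the summand of the spin$^c$ structure of $\xi$ \cite{OS5}. It vanishes if $\xi$ is overtwisted. If it is not zero, it is also not zero after a Legendrian surgery. A contact surgery with negative rational coefficient can be realized as a sequence of Legendrian surgeries \cite{DG}, so it too preserves the non-vanishing of $c^+$.

We also need the following three theorems.

\begin{theorem}[Ozsv\'ath-Szab\'o \cite{OS3}]\label{thm:symplectic}
If $X$ is a closed symplectic 4-manifold with $b_2^+(X)\geq 2$ and canonical spin$^c$ structure $\kk$, then $\Phi(X,\kk)=1$.
\end{theorem}

\begin{theorem}[\cite{E, OS1, P}; see \cite{Gh1, Gh2}]\label{thm:cap}
Let $(Z,\xi)$ be a weakly convex boundary component of a compact symplectic 4-manifold $P$. There is a compact 4-manifold $V$ with $\partial V=-Z$ and $b_2^+(V)\geq 2$ such that the symplectic form extends to $P\cup V$, and
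\[
F^{\mix}_{V,\kk}(\Theta)=c^+(\xi).
\]
Here $\kk$ is the canonical spin$^c$ structure, and $V$ minus a ball is seen as a cobordism from $S^3$ to $-Z$.
\end{theorem}

The manifold $V$ is obtained by attaching Legendrian 2-handles until the boundary becomes an integer homology sphere, and then adding Eliashberg's cap.

\begin{theorem}[Baldwin {\cite[Theorem 1.2]{Bal}}]\label{thm:baldwin}
Let $(Z',\xi')$ be supported by an open book with disconnected binding. Let $(Z,\xi)$ be supported by the open book obtained by capping off one boundary component $B$ of the page with a disc. Let $W$ be the trace of the page-framed surgery on $B$, seen as a cobordism from $-Z$ to $-Z'$. Then $F^+_{W,\s}(c^+(\xi))=c^+(\xi')$ for some spin$^c$ structure $\s$ on $W$.
\end{theorem}

\subsection{A dual pair of contact classes}\label{sec:dual}

The next lemma is a variation on the non-vanishing arguments of \cite{KMOS, OS1, Gh2}. The hypothesis on the Thurston norm is what allows us to work with untwisted coefficients.

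\begin{lemma}\label{lem:dual}
Let $Z$ be a closed oriented irreducible 3-manifold with $b_1(Z)=1$ and non-zero Thurston norm. There are positive contact structures $\xi_+$ on $Z$ and $\xi_-$ on $-Z$ such that
\[
\langle c^+(\xi_+),\,\delta c^+(\xi_-)\rangle=1 .
\]
\end{lemma}

\begin{proof}
Let $\Sigma$ be a norm-minimizing surface that represents a generator of $H_2(Z,\Z)\cong\Z$. All the spheres and tori in $Z$ are null-homologous, so we can suppose that every component of $\Sigma$ has genus at least $2$. By Gabai's theorem \cite{G}, the surface $\Sigma$ is a union of leaves of a smooth co-oriented taut foliation. By Eliashberg and Thurston \cite{ET}, this foliation is approximated by contact structures $\xi_+$ and $\xi_-$ such that $Z\times[-1,1]$ is a weak symplectic filling of $(Z,\xi_+)\sqcup(-Z,\xi_-)$.

We close up the two boundary components with the caps $V_+$ and $V_-$ of Theorem \ref{thm:cap}. The result is a closed symplectic manifold $X$ with canonical spin$^c$ structure $\kk$. Since $\xi_+$ is homotopic to the tangent field of the foliation, we have
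\[
\langle c_1(\kk),[\Sigma]\rangle=\pm\chi(\Sigma)\neq 0 .
\]
From Theorem \ref{thm:cap} we get $\delta c^+(\xi_-)=F^-_{V_-,\kk}(\Theta)$. Using \eqref{eq:duality} and the composition law, we obtain
\[
\langle c^+(\xi_+),\delta c^+(\xi_-)\rangle
=\big\langle F^+_{V_-^t,\kk}\circ F^{\mix}_{V_+,\kk}(\Theta),\,\Theta\big\rangle
=\sum_{\s}\Phi(X,\s),
\]
where $\s$ ranges over the spin$^c$ structures on $X$ that agree with $\kk$ on each side of $Z$. By the Mayer-Vietoris sequence these are $\s_e=\kk+e\,\mathrm{PD}[\Sigma]$, for $e\in\Z$. As $\Sigma$ has self-intersection zero,
\[
c_1(\s_e)^2=c_1(\kk)^2+4e\,\langle c_1(\kk),[\Sigma]\rangle .
\]
This equals $2\chi(X)+3\sigma(X)=c_1(\kk)^2$ only if $e=0$. The sum therefore reduces to $\Phi(X,\kk)$, which is $1$ by Theorem \ref{thm:symplectic}.
\end{proof}

\subsection{Contact structures on the fillings}\label{sec:fillings}

Let $J$ be a framed knot in a closed oriented 3-manifold $Z$, and suppose that
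\begin{equation}\label{eq:primitive}
\text{some class in $H^1(Z,\Z)$ takes the value $1$ on $J$.}
\end{equation}
For $r\in\Q$ let $Z_r$ be the $r$-surgery on $J$. For $r\in\Z$ let $W_r$ be the trace of this surgery, which is a cobordism from $Z$ to $Z_r$. The same manifold with the opposite orientation, $-W_r$, is a cobordism from $-Z$ to $-Z_r$.

\begin{remark}\label{rem:unique}
Each spin$^c$ structure on $Z$ has exactly one extension to $W_r$. Indeed, an extension exists because $H^3(W_r,Z)=0$. It is unique because the coboundary map $H^1(Z,\Z)\to H^2(W_r,Z)\cong\Z$ is the evaluation on $J$, which is surjective by \eqref{eq:primitive}.
\end{remark}

\begin{lemma}\label{lem:family}
Let $\xi$ be a positive contact structure on $Z$, and suppose that $F^+_{-W_r}(c^+(\xi))\neq 0$ for some $r\in\Z$. Then, for every rational $r'\geq r$, the manifold $Z_{r'}$ carries a positive contact structure with non-zero invariant.
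\end{lemma}

\begin{proof}
We proceed in three steps.
\begin{itemize}
\item \emph{Step 1: there is an open book supporting $\xi$ such that $J$ is transverse to the pages and meets each of them once.}

We can place a Legendrian representative of $J$ on a page $P$ of some supporting open book, see \cite{Etn}. Pick a point $x\in P$ close to $\partial P$, and join it to $J$ by an arc in $P$ whose interior misses $J$. The constant section $\{x\}\times S^1$ is a small meridian of the binding. We modify this section in a short interval of pages around $P$, where we let the point run along the arc, once around $J$, and back along the arc. The new section is a band sum of $J$ with the small meridian. This meridian bounds a disc whose interior is disjoint from $J$ and from the band, so the new section is isotopic to $J$.

\item \emph{Step 2: the manifold $Z_r$ carries a positive contact structure $\xi_r$ such that $c^+(\xi_r)=F^+_{-W_r}(c^+(\xi))$.}

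By Step 1 we can represent the monodromy by a map $\varphi$ that is the identity on a disc $D\subset P$, in such a way that $J$ is the core of $D\times S^1$. Let $P'$ be $P$ minus the interior of $D$, and let $B=\partial D$. The open books $(P',\varphi\circ T_B^k)$, for $k\in\Z$, describe all the integral surgeries on $J$. We choose the one that describes $Z_r$, and we call $\xi_r$ the contact structure that it supports.

Capping off $B$ gives back $(P,\varphi)$, and the cobordism of Theorem \ref{thm:baldwin} is $-W_r$. Hence $c^+(\xi_r)=F^+_{-W_r,\s}(c^+(\xi))$ for some $\s$. If this class is not zero, $\s$ extends the spin$^c$ structure of $\xi$. This is in any case true of the structure in Baldwin's theorem, which restricts on both ends to the spin$^c$ structures of the contact classes. By Remark \ref{rem:unique} no other spin$^c$ structure contributes to $F^+_{-W_r}(c^+(\xi))$, and the claim follows.

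\item \emph{Step 3: the surgeries with $r'>r$.}

Let $m\subset P'$ be a curve parallel to $B$. It is homologically non-trivial in $P'$, because $P'$ has at least two boundary components. We can therefore realize it as a Legendrian knot in $(Z_r,\xi_r)$ whose contact framing is the page framing. Seen in $Z$, the curve $m$ is a meridian of $J$ and the page framing is its zero framing. By a slam dunk, the $\rho$-surgery on $m$ turns $Z_r$ into $Z_{r-1/\rho}$. To reach $Z_{r'}$ we take $\rho=-1/(r'-r)$, which is negative. Since $c^+(\xi_r)\neq 0$, the resulting contact structure has non-zero invariant.
\end{itemize}
This proves the lemma.
\end{proof}

We can now prove the theorem on Dehn fillings.

\begin{namedtheorem}[\ref{thm:fillings}]
Let $Y$ be the exterior of a null-homologous knot in a rational homology sphere. Suppose that $Y(\lambda)$ is irreducible and that its Thurston norm is not zero. Then there is $n_0\in\Z$ such that $Y(t)$ is tight for every $t\in\Q$ with $|t-n_0|\geq 1$. Tightness is detected by the Ozsv\'ath-Szab\'o contact invariant.
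\end{namedtheorem}

\begin{proof}
Let $Z=Y(\lambda)$ and let $J\subset Z$ be the core of the filling, framed by $\mu$. The knot $J$ meets a capped Seifert surface once, so \eqref{eq:primitive} holds. The meridian of $J$ is $\lambda$, hence $Z_r=Y(\varepsilon r)$ for all $r\in\Q$ and a fixed sign $\varepsilon$.

We have $b_1(Z)=1$, so Lemma \ref{lem:dual} provides contact structures $\xi_\pm$. We write $c_+\in HF^+(-Z)$ and $c_-\in HF^+(Z)$ for their invariants. For $r\in\Z$ we set
\[
a_r=F^+_{-W_r}(c_+)\in HF^+(-Z_r),\qquad b_r=F^+_{W_r}(c_-)\in HF^+(Z_r).
\]
\begin{itemize}
\item \emph{Step 1: if $a_r\neq 0$ then $Z_{r'}$ is tight for all $r'\geq r$, and if $b_r\neq 0$ then $Z_{r'}$ is tight for all $r'\leq r$.}

The first claim is Lemma \ref{lem:family} for $(Z,\xi_+)$. The second is the same lemma for $(-Z,\xi_-)$, since reversing the orientation changes the sign of all the surgery coefficients.

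\item \emph{Step 2: if $a_r=0$ then $b_{r-1}\neq 0$.}

The sequence \eqref{eq:triangle}, for the manifold $-Z$ and the coefficient $-r$, reads
\[
HF^+(-Z_{r-1})\xrightarrow{\;F^+_{W_{r-1}^t}\;}HF^+(-Z)\xrightarrow{\;F^+_{-W_r}\;}HF^+(-Z_r).
\]
If $a_r=0$, we have $c_+=F^+_{W^t_{r-1}}(z)$ for some $z$. Let $\s$ be the unique extension to $W_{r-1}$ of the spin$^c$ structure of $c_-$. By Lemma \ref{lem:dual} and \eqref{eq:duality},
\[
1=\langle c_+,\delta c_-\rangle=\langle z,F^-_{W_{r-1},\s}(\delta c_-)\rangle=\langle z,\delta b_{r-1}\rangle .
\]
In particular $b_{r-1}\neq 0$.

\item \emph{Step 3: conclusion.}

Let $A=\{r\in\Z\mid a_r\neq 0\}$. If $A$ is not bounded below, all the $Z_{r'}$ are tight by Step 1. If $A$ is empty, then $b_r\neq 0$ for every $r$ by Step 2, and again all the $Z_{r'}$ are tight. In these two cases any $n_0$ works.

Otherwise $A$ has a minimum $r_0$. Then $a_{r_0}\neq 0$, and $b_{r_0-2}\neq 0$ by Step 2. By Step 1 the manifold $Z_{r'}$ is tight whenever $r'\geq r_0$ or $r'\leq r_0-2$. We take $n_0=\varepsilon(r_0-1)$.
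\end{itemize}
In each case the contact structure comes from Lemma \ref{lem:family}, so its invariant is not zero.
\end{proof}

\begin{remark}
The proof gives no information on the position of $n_0$. This is why in the next section we resample the random word, instead of looking for a particular subword in it.
\end{remark}

\section{From Dehn fillings to random walks}\label{sec:random}

We fix an admissible measure $\nu$ and we denote by $G$ the group generated by its support. We write $\D_\pm$ for the disc sets of $H_\pm$, so that $M(w)$ is the manifold with disc sets $\D_-$ and $w\D_+$.

\subsection{Curves and random disc sets}

A subgroup of $\Mod(S)$ is \emph{complete} if the fixed points of its pseudo-Anosov elements are dense in the space of projective measured laminations. The group $G$ is complete. Indeed, the separating curves are dense. If $\alpha$ and $\beta$ are separating curves that fill $S$, the pseudo-Anosov maps $T_\alpha^kT_\beta^{-k}$ lie in $G$ for infinitely many $k>0$, and their fixed points converge to $\alpha$ and $\beta$. We can therefore use the following result.

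\begin{theorem}[Maher \cite{Mah}, Lubotzky-Maher-Wu \cite{LMW}]\label{thm:LMW}
Let $\D$ be the disc set of a handlebody, and let $w_n$ be a finitely supported random walk whose support generates, as a semigroup, a complete subgroup of $\Mod(S)$. There are $L,C>0$ and $\rho<1$ such that
\[
\Prob\big(d(\D,w_n\D)\leq Ln\big)\leq C\rho^n .
\]
\end{theorem}

\begin{lemma}\label{lem:far}
Let $\D$ be the disc set of a handlebody. There are $C>0$ and $\rho<1$ such that, for every curve $\gamma$ and every $m$,
\[
\Prob\big(d(\gamma,w_m\D)\leq 2\big)\leq C\rho^m .
\]
\end{lemma}

\begin{proof}
Let $w_m'$ be an independent copy of $w_m$. If both $w_m\D$ and $w_m'\D$ are within distance $2$ of $\gamma$, then $d(\D,w_m^{-1}w'_m\D)\leq 4$. Since $\nu$ is symmetric, $w_m^{-1}w_m'$ has the law of $w_{2m}$. Hence
\[
\Prob\big(d(\gamma,w_m\D)\leq 2\big)^2\leq \Prob\big(d(\D,w_{2m}\D)\leq 4\big).
\]
The right-hand side does not depend on $\gamma$, and it decays exponentially by Theorem \ref{thm:LMW}.
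\end{proof}

\subsection{Resampling a twist}

Let $c\subset S$ be an essential separating curve and let $\mathcal P$ be a property of closed oriented 3-manifolds.

\begin{definition}
The property $\mathcal P$ has \emph{at most $k$ exceptions along $c$} if the following holds for all the disc sets $\D$, $\D'$ of handlebodies such that $d(c,\D)\geq 3$ and $d(c,\D')\geq 3$. There are at most $k$ integers $j$ for which the manifold with disc sets $\D$ and $T_c^j\D'$ fails to have $\mathcal P$.
\end{definition}

\begin{prop}\label{prop:resample}
If $\mathcal P$ has at most $k$ exceptions along $c$, there is $C>0$ such that for all $n\geq 2$ the probability that $M(w_n)$ fails to have $\mathcal P$ is at most $C/\log n$.
\end{prop}

\begin{proof}
It is enough to consider large $n$.
\begin{itemize}
\item \emph{Step 1: a block of steps can be a uniformly distributed power of a twist.}

Some non-trivial power of $T_c$ is a product of elements of the support of $\nu$. Its square $\tau$ is a product of an even number $\ell$ of them. Since $\nu$ is symmetric, the identity is also a product of $\ell$ elements of the support. Thus
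\[
p=\min\{\nu^{*\ell}(\tau),\nu^{*\ell}(1)\}\in(0,1).
\]
For every $N$ and every $0\leq j<N$ we get $\nu^{*\ell N}(\tau^j)\geq p^N$. The elements $\tau^j$ are distinct, so we can write
\[
\nu^{*\ell N}=q\,u_N+(1-q)\,\nu',\qquad q=Np^N,
\]
where $u_N$ is the uniform measure on $\{1,\tau,\dots,\tau^{N-1}\}$ and $\nu'$ is a probability measure. In other words, the product of a block of $\ell N$ steps can be sampled by tossing a coin with success probability $q$, and then using $u_N$ in case of success and $\nu'$ otherwise.

\item \emph{Step 2: there is a successful block in the middle of the word.}

We set
\[
N=\left\lfloor\frac{\log n}{2\log(1/p)}\right\rfloor,\qquad m=\left\lfloor\frac n3\right\rfloor,
\]
so that $q\geq n^{-1/2}$. Between the first $m$ and the last $m$ steps we choose $\lfloor m/\ell N\rfloor$ disjoint blocks, and we sample them independently as in Step 1. The probability that none is successful is at most
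\[
\exp\big(-n^{-1/2}\lfloor m/\ell N\rfloor\big),
\]
which is smaller than $1/n$ for large $n$.

We condition on the outcomes of the coins, assuming at least one success, and we look at the first successful block. Then
\[
w_n=x_0\,x_1\,\tau^j\,y_1\,y_0 .
\]
Here $x_0$ and $y_0$ are the products of the first and of the last $m$ steps, and $j$ is uniform in $\{0,\dots,N-1\}$. The five variables $x_0,x_1,j,y_1,y_0$ are independent.

\item \emph{Step 3: the curve $c$ is far from both disc sets.}

After applying $(x_0x_1)^{-1}$, we see that $M(w_n)$ is the manifold with disc sets $\D$ and $\tau^j\D'$, where
\[
\D=(x_0x_1)^{-1}\D_-,\qquad \D'=y_1y_0\D_+ .
\]
We have
\[
d(c,\D)=d(x_1c,\,x_0^{-1}\D_-),\qquad d(c,\D')=d(y_1^{-1}c,\,y_0\D_+).
\]
Both $x_0^{-1}$ and $y_0$ have the law of $w_m$, and they are independent of $x_1$ and $y_1$. The bound in Lemma \ref{lem:far} is uniform in the curve. Hence both distances are at least $3$, except on an event of probability $O(\rho^m)$ for some $\rho<1$.

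\item \emph{Step 4: conclusion.}

Fix $x_0,x_1,y_1,y_0$ such that both distances are at least $3$. The maps $\tau^j$ are distinct powers of $T_c$, so at most $k$ values of $j$ give a manifold without $\mathcal P$. As $j$ is still uniform, this happens with probability at most $k/N$. Altogether, $M(w_n)$ fails to have $\mathcal P$ with probability at most
\[
\frac kN+\frac1n+O(\rho^m)=O\Big(\frac1{\log n}\Big).
\]
\end{itemize}
This is the required bound.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{namedtheorem}[\ref{thm:notL}]
Let $g\geq 2$ and let $\nu$ be admissible. Then $M(w_n)$ is an $L$-space with probability at most $C/\log n$.
\end{namedtheorem}

\begin{proof}
Let $c$ be any essential separating curve. By Lemma \ref{lem:twist} and Proposition \ref{prop:two}, the property of not being an $L$-space has at most two exceptions along $c$. We conclude by Proposition \ref{prop:resample}.
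\end{proof}

\begin{namedtheorem}[\ref{thm:tight}]
Let $g\geq 4$ and let $\nu$ be admissible. Then $M(w_n)$ is tight with probability at least $1-C/\log n$.
\end{namedtheorem}

\begin{proof}
Since $g\geq 4$, we can choose a curve $c$ that separates $S$ into two halves of genus at least $2$. By Proposition \ref{prop:resample}, it suffices to show that tightness has at most two exceptions along $c$. Take a splitting whose disc sets are both at distance at least $3$ from $c$, and let $Y$ be the exterior of $c$. The manifolds $Y(j)$, for $j\in\Z$, all have the same homology, and there are two cases.
\begin{itemize}
\item They are rational homology spheres. By Lemma \ref{lem:twist} the hypotheses of Theorem \ref{thm:fillings} hold, so $Y(j)$ is tight for all $j$ but at most one.

\item They have $b_1>0$. The manifold $Y$ is irreducible by Lemma \ref{lem:twist}, so any two reducible filling slopes are at distance at most one, by Gordon and Luecke \cite{GL}. The slopes of $Y(j)$ and $Y(j')$ are at distance $|j-j'|$, hence at most two of the $Y(j)$ are reducible. The others support a co-orientable taut foliation \cite{G}, and therefore are tight \cite{ET, Bow, KR}.
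\end{itemize}
In both cases there are at most two exceptions.
\end{proof}

\section{Questions and further developments}\label{sec:questions}

\textbf{Foliations and orders.}
Proposition \ref{prop:resample} applies to any property. It therefore reduces the $L$-space conjecture for random 3-manifolds to a uniform statement on Dehn fillings.

\begin{question}
Is there a constant $k$ such that, for every null-homologous knot with irreducible exterior and irreducible $0$-surgery, all but at most $k$ of the $1/n$-surgeries support a co-orientable taut foliation and have left-orderable fundamental group?
\end{question}

By Proposition \ref{prop:two} and \cite{GL}, the $L$-space conjecture predicts a positive answer. Conversely, a positive answer and Theorem \ref{thm:notL} would show that the conjecture holds for a random 3-manifold with probability tending to one.

\medskip

\textbf{Limitations of the method.}
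In genus 2 and 3 every separating curve bounds a punctured torus. The $0$-surgery then contains a non-separating torus, and the degree argument in Lemma \ref{lem:dual} breaks down. We expect that twisted coefficients can repair this, but we have not proved it. The restriction on the orientation looks more serious, because it comes from our lack of control on $n_0$.

\begin{question}
Does a random 3-manifold carry positive tight contact structures for both of its orientations?
\end{question}

Finally, the rate $1/\log n$ comes from resampling a single block of the word, and we do not expect it to be sharp.

\begin{question}
Does the probability that $M(w_n)$ is an $L$-space decay exponentially?
\end{question}

\end{document}
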